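\documentclass[11pt,reqno]{amsart}

\usepackage[margin=1.0in]{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathrm F}
\newcommand{\op}{\mathrm{op}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spanop}{\operatorname{span}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}

\title[The optimal proportional Dvoretzky-Rogers factorization]
{Maximal-volume bases and the optimal proportional Dvoretzky-Rogers factorization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46B07; Secondary 46B20, 52A21, 41A65, 60B20}

\keywords{Dvoretzky-Rogers factorization, maximal-volume bases, spectral
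sparsification, sampling recovery, Gaussian polytopes}


\begin{document}

\begin{abstract}
We determine the order of the constant in the proportional
Dvoretzky-Rogers factorization. For every $n$-dimensional normed space
$X$ there is $m\ge(1-\varepsilon)n$ such that the formal identity
$\ell_2^m\to\ell_\infty^m$ factors through $X$ with constant
$C/\sqrt\varepsilon$. This improves the bound $C/\varepsilon$ of
Giannopoulos, and it is optimal whenever $\varepsilon\ge n^{-1/3}\log n$.
For smaller $\varepsilon$, including $m=n$, the best constant lies
between $cn^{1/6}/\sqrt{\log n}$ and $2n^{1/6}$.

Both main estimates use penalized minima, in the manner of Friedland's
variational sparsification. For the upper bound, a partial sparsification
step selects the vectors to be discarded from a maximal-volume basis.
The step preserves the total weight exactly, and this allows a
determinant estimate to be reused at every stage. For the lower bound,
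a second variation turns any factorization through a Gaussian polytope
into one with few nonzero coefficients.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Every $n$-dimensional normed space contains nearly $n$ vectors whose
linear combinations are bounded below by the $\ell_\infty$ norm of the
coefficients, and above by a multiple of their $\ell_2$ norm. This is
the proportional Dvoretzky-Rogers theorem of Bourgain and Szarek
\cite{BS}. The multiple depends only on the proportion $\varepsilon$
of dimensions given up. Finding its order as $\varepsilon\to0$ has been
an open problem; see \cite{G96,GM}.

The best earlier estimate, $C/\varepsilon$, can be obtained by selecting
a well-conditioned subset of the contact points of an extremal
ellipsoid. We start instead from a basis of maximal volume in the unit
ball. In that basis the problem becomes one of recovery: choose
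$\varepsilon n$ coordinates from which every point of the ball can be
reconstructed linearly with small Euclidean error. We find these
coordinates by repeated variational sparsification.

It is convenient to work with the adjoint factorization. For a real
normed space $X$ of dimension $n\ge2$ and an integer $0\le k<n$, put
$m=n-k$ and
$$
 \delta_k(X)=\inf\bigl\{\|\alpha\|\,\|\beta\|:\
 \alpha:\ell_1^m\to X,\ \beta:X\to\ell_2^m,\ \beta\alpha=I_m\bigr\},
 \qquad D(n,k)=\sup_X\delta_k(X).
$$
Clearly $\delta_k(X)\ge1$, and $\delta_k(X)$ is nonincreasing in $k$.
By duality and the Hahn-Banach theorem, $\delta_k(X^*)$ is the infimum
of the numbers $\Delta$ for which there are $x_1,\ldots,x_m\in X$ with
$$
 \max_i|t_i|\le\Bigl\|\sum_it_ix_i\Bigr\|
 \le\Delta\Bigl(\sum_it_i^2\Bigr)^{1/2}\qquad(t\in\R^m).
$$
Thus $D(n,k)$ is the best Dvoretzky-Rogers constant in codimension $k$.

\paragraph{Main estimates.}
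Theorems~\ref{basis:main}, \ref{full:main} and~\ref{gauss:main} give,
for all $n\ge2$ and $0\le k<n$,
\begin{align}\label{intro:main}
 c\min\left\{\sqrt{\frac nk},\frac{n^{1/6}}{\sqrt{\log n}}\right\}
 \le D(n,k)\le
 C\min\left\{\sqrt{\frac nk},\,n^{1/6}\right\},
\end{align}
where $c,C>0$ are absolute and $\sqrt{n/0}=\infty$. In particular,
\begin{align}\label{intro:proportional}
 D(n,k)\asymp\sqrt{n/k}\qquad(n^{2/3}\log n\le k<n).
\end{align}
The optimal order in the proportional theorem is therefore
$\varepsilon^{-1/2}$. For $k<n^{2/3}\log n$ the two sides of
\eqref{intro:main} differ by a factor of at most $C\sqrt{\log n}$.
We do not close this last gap.

\paragraph{Earlier bounds.}
Dvoretzky and Rogers \cite{DR} obtained a bounded constant for $m$ of
order $\sqrt n$, and Bourgain-Szarek \cite{BS} reached proportional
dimension. With $\varepsilon=k/n$, Szarek-Talagrand \cite{ST} proved
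$D(n,k)\le C\varepsilon^{-2}$. Giannopoulos lowered this to
$C\varepsilon^{-3/2}$ in \cite{G95} and to $C\varepsilon^{-1}$ in
\cite{G96}. Youssef \cite{Y} derived the last bound from restricted
invertibility. Recently Friedland-Naor-Youssef \cite{FNY} found, in every
$n$-dimensional space, an invertible matrix $M$ with
\begin{align}\label{intro:fny}
 \Bigl(\sum_{i=1}^n\|Me_i\|_X^2\Bigr)^{1/2}
 \|M^{-1}\|_{X\to\ell_2^n}\le2n^{2/3};
\end{align}
we follow the account in \cite[Appendix~B]{F}. Discarding the $k$
longest columns gives $D(n,k)\le2n^{2/3}/\sqrt{k+1}$. For fixed
$\varepsilon$ this grows with $n$.

In the other direction, Szarek \cite{Sz90} showed that $D(n,0)$ grows
at least like $n^{1/10}$, up to logarithmic factors. The square-root
scale in \eqref{intro:proportional} already occurs in Rudelson's work
\cite{R} on contact points and factorizations of Dvoretzky-Rogers type.
The new feature of our lower bound is its range in $k$, with no
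logarithmic loss down to $k=n^{2/3}\log n$. At $k=0$, Friedland's lower
bound for the distance to the cube \cite[Theorem~7.1]{F} already implies
$D(n,0)\ge cn^{1/6}/(\log n)^{5/6}$.

\subsection{An exact equation and a renewable width estimate}

Take coordinates in a maximal-volume basis of the unit ball $K$.
Every minor of a matrix with columns in $K$ then has absolute value at
most one. Suppose the coordinates carry weights $w_i\ge0$ with
$\sum_iw_i=n$. Lemma~\ref{basis:width} shows that, in the weighted
Euclidean seminorm, $K$ lies within distance $\sqrt{en/j}$ of a
$j$-dimensional subspace. The subspace depends on the weights, but the
bound depends only on their sum.

We reduce the support of $w$ with the partial step of
\cite[Section~3]{F}. That step minimizes a spectral barrier minus a
quadratic term, and it can preserve a linear equation exactly. We
preserve $\sum_iw_i=n$. The width estimate is then available after every
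step, and the approximating subspace can be chosen again for the new
weights. The resulting errors are summable.

\subsection{Sparse factorizations of Gaussian polytopes}

A factorization through a random polytope may use arbitrary convex
combinations of its vertices, and these are too numerous for a union
bound. Theorem~\ref{sparse:main} replaces a factorization with constant
$\Delta$ by one with constant $e\Delta$ and only
$O(\Delta^2n\log^2n)$ nonzero coefficients. It adapts the entropy penalty
and the nilpotent variations of \cite[Section~5]{F} to an objective that
controls every vertex at once.

The sparse factorizations have metric entropy $O(\Delta^2n\log^3n)$.
When $\Delta^2$ is a small multiple of $n/k$, each of them is excluded
outside an event of probability $Ce^{-ck^2}$. Comparing the two
exponents gives the threshold $k=n^{2/3}\log n$.

\paragraph{Organization and notation.}
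Section~\ref{partial:section} contains the partial step, and
Section~\ref{basis:section} proves the bound $C\sqrt{n/k}$.
Section~\ref{full:section} treats $k=0$. Sections~\ref{sparse:section}
and~\ref{gauss:section} prove the lower bound.
We write $[n]=\{1,\ldots,n\}$ and $|\cdot|$ for the Euclidean norm or
the cardinality. The operator and Frobenius norms are $\|\cdot\|_\op$
and $\|\cdot\|_\F$, and $s_j^\uparrow$ is the $j$th smallest singular
value. Logarithms are natural. Unnumbered constants $c,C>0$ are absolute
and need not be the same in different formulas.

\section{A partial step with one exact equation}\label{partial:section}

The following lemma is, up to constants, a special case of
\cite[Lemma~3.4]{F}. It is a partial-coloring form of the sparsification
theorem of \cite{BSS}; see also \cite{RR}. We include Friedland's
variational argument, which is short when there is only one equation.

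\begin{lemma}[Partial step]\label{partial:lemma}
Let $q\ge1$ and $s\ge10$. Suppose that $u_1,\ldots,u_s\in\R^q$ satisfy
$\sum_iu_iu_i^T=I_q$, and let $\omega\in\R^s$. There is $z\in[-1,1]^s$
such that
$$
 \langle\omega,z\rangle=0,\qquad
 \Bigl\|\sum_iz_iu_iu_i^T\Bigr\|_\op\le8\sqrt{q/s},\qquad
 |\{i:z_i=-1\}|\ge s/5.
$$
\end{lemma}

\begin{proof}
Put $\lambda=q/s$, $\delta=8\sqrt\lambda$ and $Z(z)=\sum_iz_iu_iu_i^T$.
Minimize
$$
 \mathcal J(z)=-\log\det(\delta I-Z(z))-\log\det(\delta I+Z(z))
 -\lambda|z|^2
$$
over $z\in[-1,1]^s\cap\omega^\perp$ with $\|Z(z)\|_\op<\delta$.
This set contains zero. The objective is bounded below and tends to
infinity as $\|Z(z)\|_\op\to\delta$, so a minimizer $z$ exists. Let
$R_\pm=(\delta I\pm Z(z))^{-1}$ and $\theta_i=u_i^T(R_++R_-)u_i$.

The points $tz$, $0\le t\le1$, are feasible. Hence the derivative of
$\mathcal J(tz)$ at $t=1$ is nonpositive, which reads
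$$
 \delta\tr(R_++R_-)-2q\le2\lambda|z|^2\le2q.
$$
It follows that $\sum_i\theta_i\le4q/\delta=s\sqrt\lambda/2$.
So at most $s/2$ indices have $\theta_i\ge\sqrt\lambda$.

Suppose that two indices satisfy both $|z_i|<1$ and
$\theta_i<\sqrt\lambda$. Choose a nonzero $\xi\in\omega^\perp$ supported
on these two indices. Then $z+t\xi$ is feasible for small $|t|$, and
$$
 D^2\mathcal J(z)[\xi,\xi]
 =\sum_\pm\|R_\pm^{1/2}Z(\xi)R_\pm^{1/2}\|_\F^2-2\lambda|\xi|^2
 \le\Bigl(\sum_i|\xi_i|\theta_i\Bigr)^2-2\lambda|\xi|^2<0.
$$
This contradicts minimality. Therefore $|z_i|=1$ for at least $s/2-1$
indices. The point $-z$ is also a minimizer, and for one of the two at
least $s/4-1/2\ge s/5$ coordinates equal $-1$.
\end{proof}

\section{Factorization through a maximal-volume basis}\label{basis:section}

The upper bound requires neither convexity nor symmetry.

\begin{theorem}[Proportional factorization]\label{basis:main}
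There is an absolute constant $C$ with the following property. Let
$K\subset\R^n$ be a compact set spanning $\R^n$, and let
$x_1,\ldots,x_n\in K$ maximize $|\det(x_1,\ldots,x_n)|$.
For every integer $1\le k<n$ there are $I\subset[n]$ with $|I|=n-k$
and a linear map $\beta:\R^n\to\R^I$ such that
$$
 \beta x_i=e_i\quad(i\in I),\qquad
 |\beta y|\le C\sqrt{n/k}\quad(y\in K).
$$
Consequently $D(n,k)\le C\sqrt{n/k}$.
\end{theorem}

After a linear change of coordinates, we assume throughout this section
that $x_i=e_i$. Let $Y$ be a matrix with $j$ columns in $K$, and let
$Y_J$ be its submatrix with rows in a $j$-element set $J$. Substituting
the columns of $Y$ for the vectors $e_i$, $i\in J$, shows that
\begin{align}\label{basis:minors}
 |\det Y_J|\le1.
\end{align}
For $w\in[0,\infty)^n$, write $|y|_w=(\sum_iw_iy_i^2)^{1/2}$ and let
$\dist_w$ be the corresponding distance.

\paragraph{Proof strategy.}
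The set $K$ is within Euclidean distance $C\sqrt{n/k}$ of a subspace $F$
whose dimension is a small multiple of $k$. We construct weights,
supported on at most $k$ coordinates, that bound the Euclidean norm on
$F$ and do not enlarge the residuals of $K$. Weighted least squares on
these coordinates then approximates each $y\in K$ by an element of $F$.
The map $\beta$ records the error on the remaining coordinates.

\paragraph{Relation to earlier results.}
Recovery by weighted least squares, with a lower estimate on a subspace
and an upper estimate on the residuals, is the scheme used for sampling
numbers by Krieg-Ullrich \cite{KU} and Dolbeault-Krieg-Ullrich
\cite{DKU}. Their estimates for general sets ask for $p$-summable
approximation numbers with $p<2$. The decay $j^{-1/2}$ available here
is just outside that range, and a single chain of approximating
subspaces loses a power of $\log(n/k)$. We avoid this loss by applying
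\eqref{basis:minors} anew to each set of weights. Bounds on minors play
a related part in discrepancy theory \cite{LSV}, and the greedy
construction in the next lemma is standard; see \cite{BCD}.

\subsection{Weighted widths}

\begin{lemma}[Width estimate]\label{basis:width}
Let $w\in[0,\infty)^n$ satisfy $\sum_iw_i=n$. For every integer $j\ge1$
there is a subspace $G$ with $1\le\dim G\le j$ such that
$$
 \dist_w(y,G)^2\le\frac{en}j\qquad(y\in K).
$$
\end{lemma}

\begin{proof}
For $\ell=1,\ldots,j$, choose $y_\ell\in K$ to maximize the
$w$-distance from $\spanop\{y_1,\ldots,y_{\ell-1}\}$, and call this
distance $d_\ell$. Then $d_1\ge\cdots\ge d_j$ and $d_1>0$.
Let $Y$ have columns $y_1,\ldots,y_j$. The Cauchy-Binet formula and
\eqref{basis:minors} give
$$
 d_j^{2j}\le\prod_{\ell=1}^jd_\ell^2
 =\det(Y^T\diag(w)Y)
 =\sum_{|J|=j}(\det Y_J)^2\prod_{i\in J}w_i
 \le\frac{(\sum_iw_i)^j}{j!}\le\Bigl(\frac{en}j\Bigr)^j.
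$$
Take $G=\spanop\{y_1,\ldots,y_j\}$. Every point of $K$ is within
$w$-distance $d_j$ of $G$.
\end{proof}

\subsection{Reduction of the support}

Fix an integer $r\ge1$ and put $\rho=\sqrt{en/r}$. Apply
Lemma~\ref{basis:width} with $w=(1,\ldots,1)$ and $j=r$, and call the
resulting subspace $F$. Let $P$ be the orthogonal projection onto
$F^\perp$. For any weights $w$, define
$$
 \mathcal R(w)=\max_{y\in K}|Py|_w.
$$
Thus $\mathcal R(1,\ldots,1)\le\rho$. Call $w\in[0,\infty)^n$
\emph{admissible} if $\sum_iw_i=n$ and $|\cdot|_w$ is a norm on $F$.

\begin{lemma}[One reduction]\label{basis:step}
Let $w$ be admissible, let $s=|\supp w|\ge\max\{10,r\}$, and put
$\eta=(r/s)^{1/4}$. There is $w'\in[0,\infty)^n$ with $\sum_iw_i'=n$
and $|\supp w'|\le4s/5$ such that
\begin{align}
 |f|_{w'}^2&\ge(1-14\eta)|f|_w^2\qquad(f\in F),\label{basis:lower}\\
 \mathcal R(w')&\le(1+7\eta)\mathcal R(w)+2\eta\rho.\label{basis:upper}
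\end{align}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{basis:width} to $w$ with $j=\lceil\sqrt{rs}\rceil$,
obtaining a subspace $G$. Put $V=F+G$. Let $v^1,\ldots,v^q\in V$ be a
$w$-orthonormal basis of $V$ modulo its vectors of seminorm zero. Then
$1\le q\le r+j\le3\sqrt{rs}$. The vectors
$$
 u_i=\sqrt{w_i}\,(v^1_i,\ldots,v^q_i)^T\qquad(i\in\supp w)
$$
satisfy $\sum_iu_iu_i^T=I_q$. Apply Lemma~\ref{partial:lemma} to them
with $\omega_i=w_i$. Set $w_i'=w_i(1+z_i)$ on $\supp w$, and $w_i'=0$
elsewhere.

The total weight is unchanged, at least $s/5$ weights become zero, and
$0\le w_i'\le2w_i$. Since $8\sqrt{q/s}\le8\sqrt3\,\eta\le14\eta$,
\begin{align}\label{basis:spectral}
 (1-14\eta)|v|_w^2\le|v|_{w'}^2\le(1+14\eta)|v|_w^2\qquad(v\in V).
\end{align}
This contains \eqref{basis:lower}.

Let $y\in K$, and write $Py=v+h$, where $v$ is a $w$-nearest point of
$V$ to $Py$. Then $|v|_w\le|Py|_w\le\mathcal R(w)$. As $y-Py\in F\subseteq V$,
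$$
 |h|_w^2=\dist_w(y,V)^2\le\frac{en}j
 \le\rho^2\sqrt{\frac rs}=\eta^2\rho^2.
$$
Use \eqref{basis:spectral} for $v$ and the inequality $w'\le2w$ for $h$:
$$
 |Py|_{w'}\le\sqrt{1+14\eta}\,|v|_w+\sqrt2\,|h|_w
 \le(1+7\eta)\mathcal R(w)+2\eta\rho.
$$
This is \eqref{basis:upper}.
\end{proof}

\begin{lemma}[Final weights]\label{basis:weights}
Let $C_0=560^4$. There is $w\in[0,\infty)^n$ with
$$
 |\supp w|\le C_0r,\qquad
 |f|_w^2\ge\tfrac12|f|^2\quad(f\in F),\qquad
 \mathcal R(w)\le2\rho.
$$
\end{lemma}

\begin{proof}
Start from $w=(1,\ldots,1)$ and apply Lemma~\ref{basis:step} as long as
the support has more than $C_0r$ elements. Each step has $\eta<1/560$,
so \eqref{basis:lower} keeps the weights admissible.

Number the steps backwards, beginning with $\ell=0$ for the last one.
Before step $\ell$ the support has more than $(5/4)^\ell C_0r$ elements.
The parameters of the steps therefore satisfy
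$$
 \sum_\ell\eta_\ell\le\frac1{560}\sum_{\ell\ge0}(4/5)^{\ell/4}
 \le\frac{20}{560}=\frac1{28}.
$$
Hence $\prod_\ell(1-14\eta_\ell)\ge1/2$. Iterating \eqref{basis:upper}
gives
$$
 \mathcal R(w)\le\exp\Bigl(7\sum_\ell\eta_\ell\Bigr)
 \Bigl(\rho+2\rho\sum_\ell\eta_\ell\Bigr)
 \le e^{1/4}\,\frac{15}{14}\,\rho\le2\rho.\qedhere
$$
\end{proof}

\subsection{Recovery and proof of the factorization theorem}

\begin{proof}[Proof of Theorem~\ref{basis:main}]
By \eqref{basis:minors} with $j=1$, every $y\in K$ has $|y|\le\sqrt n$.
If $k<C_0$, any coordinate projection of rank $n-k$ will do.

Otherwise let $r=\lfloor k/C_0\rfloor\ge k/(2C_0)$, and take $w$ from
Lemma~\ref{basis:weights}. Choose $I\subseteq[n]\setminus\supp w$ with
$|I|=n-k$. Since $|\cdot|_w$ is a norm on $F$, each $y\in\R^n$ has a
unique $w$-nearest point $Ly\in F$. The map $L$ is linear, fixes $F$
pointwise, and satisfies $|Ly|_w\le|y|_w$. Define
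$$
 \beta y=(y-Ly)|_I.
$$
For $i\in I$ we have $|e_i|_w=0$. Thus $Le_i=0$ and $\beta e_i=e_i$.
For $y\in K$ we have $y-Ly=Py-LPy$, and hence
$$
 |\beta y|\le|Py|+|LPy|
 \le\rho+\sqrt2\,|LPy|_w
 \le\rho+\sqrt2\,\mathcal R(w)\le4\rho
 \le4\sqrt{2eC_0}\,\sqrt{n/k}.
$$
If $K$ is the unit ball of $X$, the map $\alpha e_i=x_i$, $i\in I$,
has norm at most one from $\ell_1^I$ to $X$. This gives the bound on
$D(n,k)$.
\end{proof}

\subsection{Subspaces and interpolation}

The estimate $C/\varepsilon$ gives the first corollary with
$Cn^{3/2}/k$ in place of $Cn/\sqrt k$.

\begin{corollary}[Subspaces close to $\ell_1$]
For $1\le k<n$, every $n$-dimensional normed space has a subspace $E$
of codimension $k$ with $d_{\mathrm{BM}}(E,\ell_1^{n-k})\le Cn/\sqrt k$.
There is a projection onto $E$ of norm at most $Cn/\sqrt k$.
\end{corollary}

\begin{proof}
As a map into $\ell_1^I$, the operator $\beta$ has norm at most
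$\sqrt n\cdot C\sqrt{n/k}$. Take $E=\alpha(\R^I)$ and the projection
$\alpha\beta$.
\end{proof}

\begin{corollary}[Interpolation at most Fekete points]
Let $\Omega$ be compact, and let $f_1,\ldots,f_n$ be a basis of a
subspace $V\subset C(\Omega)$. Suppose that
$\omega_1,\ldots,\omega_n\in\Omega$ maximize $|\det(f_\ell(\omega_i))|$.
For $1\le k<n$ there are $I\subset[n]$ with $|I|=n-k$ and functions
$\varphi_i\in V$, $i\in I$, such that
$$
 \varphi_i(\omega_j)=\delta_{ij}\quad(i,j\in I),\qquad
 \sum_{i\in I}\varphi_i(\omega)^2\le Cn/k\quad(\omega\in\Omega).
$$
\end{corollary}

\begin{proof}
Apply Theorem~\ref{basis:main} to $K=f(\Omega)$, where
$f=(f_1,\ldots,f_n)$, and let $\varphi_i$ be the $i$th coordinate of
$\beta\circ f$.
\end{proof}

\section{Factorization in full dimension}\label{full:section}

For $k<n^{2/3}$ the following bound is stronger than
Theorem~\ref{basis:main}.

\begin{theorem}[No discarded dimensions]\label{full:main}
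Every $n$-dimensional normed space $X$ satisfies
$\delta_0(X)\le2n^{1/6}$. Hence $D(n,k)\le2n^{1/6}$ for all $k$.
\end{theorem}

\paragraph{Relation to earlier results.}
The regularized determinant, the replacement of one column, and the
completion below are due to Friedland-Naor-Youssef \cite{FNY}, who use
them to prove \eqref{intro:fny}. We only observe that, with equal
weights, their argument bounds each column separately instead of the
quadratic mean of the columns.

\begin{proof}
Let $K$ be the unit ball of $X=(\R^n,\|\cdot\|)$ and put
$\theta=n^{1/3}$. Maximize the determinant of
$$
 A=\sum_{i=1}^nx_ix_i^T+\theta\Sigma,\qquad
 x_i\in K,\quad\Sigma\in\conv\{yy^T:y\in K\}.
$$
The maximum is attained and positive. After a linear change of
coordinates, the maximizing matrix is $A=I$. Put $b=\max_{y\in K}|y|^2$.
Moving $\Sigma$ toward $yy^T$ shows that $|y|^2\le\tr\Sigma$ for every
$y\in K$, so $\tr\Sigma=b$. Taking the trace of $A$ gives
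$\sum_i(1-|x_i|^2)=\theta b$.

Replacing $x_i$ by $y\in K$ cannot increase the determinant, so
$$
 (1-|x_i|^2)(1+|y|^2)+\langle x_i,y\rangle^2
 =\det(I-x_ix_i^T+yy^T)\le1.
$$
Choose $y$ with $|y|^2=b$. This yields
\begin{align}\label{full:defect}
 1-|x_i|^2\le1/b\qquad(1\le i\le n).
\end{align}
Summing over $i$ gives $\theta b\le n/b$, that is, $b\le n^{1/3}$.

Write $[x_1,\ldots,x_n]=HU$, where $H=(I-\theta\Sigma)^{1/2}$ and $U$
is orthogonal, with columns $u_i$. Then
$$
 u_i-x_i=(I-H)u_i=\theta\Sigma(I+H)^{-1}u_i.
$$
If $\Sigma=\sum_\ell\lambda_\ell y_\ell y_\ell^T$ is a convex
combination with $y_\ell\in K$, then for every $v$,
$$
 \|\Sigma v\|\le\sum_\ell\lambda_\ell|\langle y_\ell,v\rangle|
 \le(v^T\Sigma v)^{1/2}.
$$
The matrices $H$ and $\Sigma$ commute, so
$(I+H)^{-1}\Sigma(I+H)^{-1}\preceq\Sigma$. Moreover,
$\theta u_i^T\Sigma u_i=1-|Hu_i|^2=1-|x_i|^2$. By \eqref{full:defect},
$$
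 \|u_i\|\le1+\theta(u_i^T\Sigma u_i)^{1/2}\le1+\sqrt{\theta/b}.
$$
Take $\alpha=U$ and $\beta=U^T$. Then $\|\beta\|=\sqrt b$, and
$\|\alpha\|\,\|\beta\|\le\sqrt b+\sqrt\theta\le2n^{1/6}$.
\end{proof}

\section{Factorizations with few coefficients}\label{sparse:section}

We now turn to the lower bound. In this deterministic section the
vectors $y_j$ stand for the images, under $\beta$, of the vertices of a
polytope. Let $\mathcal P_N$ be the simplex of probability vectors
in $\R^N$.

\begin{theorem}[Sparse factorization]\label{sparse:main}
Let $N\ge8$, and let $y_1,\ldots,y_N\in\R^m$ satisfy $|y_j|\le\Delta$
and $e_1,\ldots,e_m\in\conv\{y_1,\ldots,y_N\}$. There are
$p_1,\ldots,p_m\in\mathcal P_N$ such that the matrix $Z$ with columns
$\sum_jp_{ji}y_j$ is invertible,
$$
 \max_j|Z^{-1}y_j|\le e\Delta,\qquad
 |\{(j,i):p_{ji}>0\}|\le2m+4e^2m\Delta^2\log^2N.
$$
\end{theorem}

\paragraph{Relation to earlier results.}
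Friedland \cite[Theorem~5.1]{F} penalizes an inverse trace by the
entropy of the coefficients. He counts the coefficients along variations
for which the inverse is affine, and we use the same two devices.
An inverse trace controls the numbers $|Z^{-1}y_j|$ only on average, and
the vertices for which they are large need a separate argument in
\cite[Section~7]{F}. A factorization bounds all of these numbers, and a
high power mean lets us retain that bound at the minimum.

\begin{proof}
Put $q=\log N>2$ and $\lambda=1/(m\log N)$. For invertible $Z$, write
$c_j=Z^{-1}y_j$ and $E_j=|c_j|^2$. On $(\mathcal P_N)^m$, minimize
$$
 \mathcal J(p)=\frac1q\log\sum_{j=1}^NE_j^q+\lambda\sum_{i=1}^mH(p_i),
 \qquad H(p_i)=-\sum_jp_{ji}\log p_{ji},
$$
where $\mathcal J=+\infty$ if $Z$ is singular.

\emph{Attainment and the uniform bound.}
We have $0\le H\le\log N$ and $\mathcal J\ge\log\max_jE_j$.
Since $e_i\in\conv\{y_j\}$, we also have
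$|Z^{-1}e_i|^2\le\max_jE_j$. Thus $Z^{-1}$ is bounded on each sublevel
set, these sets are compact, and the minimum is attained. Coefficients
representing $Z=I$ give a value of at most $\log\Delta^2+2$.
At the minimum, therefore,
\begin{align}\label{sparse:energy}
 \max_jE_j\le e^2\Delta^2.
\end{align}

\emph{Second variation in one column.}
Fix $i$ and let $S_i=\supp p_i$. For $\xi\in\R^{S_i}$ put
$z_j=\sqrt{p_{ji}}\,\xi_j$ and
$$
 u=T_i\xi=\sum_{j\in S_i}z_jc_j\in\R^m.
$$
Let $W_i$ be the subspace of those $\xi$ with $\sum_jz_j=0$ and
$\langle u,e_i\rangle=0$. Its dimension is at least $|S_i|-2$.

For $\xi\in W_i$ and small $|t|$, we may replace $p_i$ by $p_i+tz$.
This changes $Z$ to $Z(I+tue_i^T)$. Since $(ue_i^T)^2=0$, the vectors
$c_j$ become exactly
$$
 c_j(t)=c_j-t\langle c_j,e_i\rangle u.
$$
At $t=0$ we obtain
$$
 E_j''=2\langle c_j,e_i\rangle^2|u|^2,\qquad
 (E_j')^2\le4E_j\langle c_j,e_i\rangle^2|u|^2,
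$$
and so
$$
 \frac1q(E_j^q)''=E_j^{q-1}E_j''+(q-1)E_j^{q-2}(E_j')^2
 \le4qE_j^{q-1}\langle c_j,e_i\rangle^2|u|^2.
$$
Define
$$
 \varphi_i=\frac{\sum_jE_j^{q-1}\langle c_j,e_i\rangle^2}{\sum_jE_j^q},
 \qquad\text{so that}\qquad\sum_{i=1}^m\varphi_i=1.
$$
Since $(\log f)''\le f''/f$ for positive $f$, the first term of
$\mathcal J$ has second derivative at most $4q\varphi_i|u|^2$.
The entropy term has second derivative
$-\lambda\sum_jz_j^2/p_{ji}=-\lambda|\xi|^2$. Minimality gives
\begin{align}\label{sparse:curvature}
 \lambda|\xi|^2\le4q\varphi_i|T_i\xi|^2\qquad(\xi\in W_i).
\end{align}

\emph{The coefficient count.}
By \eqref{sparse:energy},
$\|T_i\|_\F^2=\sum_jp_{ji}E_j\le e^2\Delta^2$. Summing
\eqref{sparse:curvature} over an orthonormal basis of $W_i$ gives
$\lambda(|S_i|-2)\le4e^2q\varphi_i\Delta^2$. Summing over $i$, we conclude
that
$$
 \sum_i|S_i|\le2m+\frac{4e^2q\Delta^2}\lambda
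 =2m+4e^2m\Delta^2\log^2N.\qedhere
$$
\end{proof}

\section{The lower bound for Gaussian polytopes}\label{gauss:section}

\subsection{Statement and Gaussian estimates}

Let $n\ge2$, let $g_1,\ldots,g_{2n}$ be independent standard Gaussian
vectors in $\R^n$, and put $\Gamma=[g_1,\ldots,g_{2n}]$. Almost surely,
$\conv\{\pm g_1,\ldots,\pm g_{2n}\}$ is the unit ball of a normed space
$X_\Gamma$. The use of such spaces goes back to Gluskin \cite{Gl} and,
for this problem, to Szarek \cite{Sz90}.

\begin{theorem}[Optimality]\label{gauss:main}
With probability at least $1-Ce^{-cn}$, simultaneously for all
$0\le k<n$,
$$
 \delta_k(X_\Gamma)\ge c\sqrt{n/d},\qquad
 d=\max\{k,\lceil n^{2/3}\log n\rceil\}.
$$
\end{theorem}

We use two known estimates. By the standard bounds for the extreme
singular values of a Gaussian matrix \cite{DS}, the event
\begin{align}\label{gauss:event}
 \mathcal G=\Bigl\{\frac n{16}I\preceq\Gamma\Gamma^T\preceq9nI\Bigr\}
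\end{align}
has probability at least $1-2e^{-cn}$. Next, an $a\times a$ standard
Gaussian matrix $G$ satisfies
\begin{align}\label{gauss:szarek}
 \mathbb P\{s_j^\uparrow(G)>Cj/\sqrt a\}\le Ce^{-cj^2}
 \qquad(1\le j\le a/2).
\end{align}
This is due to Szarek \cite{Sz91}; see also \cite{DS}. We quote it in
the corrected range recorded in \cite[(6.2)]{F}.

\subsection{A fixed coefficient matrix}

The conditioning in the next proof follows the first step of the proof
of the perturbation theorem in \cite[Section~6]{F}.

\begin{lemma}\label{gauss:fixed}
There are absolute constants $c_1,C_1>0$ with the following property.
Let $k\ge0$ and $d\ge1$ be integers with $k\le d\le n/8$, and put
$m=n-k$. If $A$ is a deterministic $2n\times m$ matrix with
$\|A\|_\F^2\le m$, then
$$
 \mathbb P\{s_d^\uparrow(\Gamma A)>C_1d/\sqrt n\}\le C_1e^{-c_1d^2}.
$$
\end{lemma}

\begin{proof}
The singular values of $\Gamma A$ have the same law as those of $GT$,
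where $G$ is an $n\times m$ standard Gaussian matrix and $T\succeq0$ is
diagonal with $\tr T^2\le m$. At least $m_1=\lceil m/2\rceil$ diagonal
entries of $T$ are at most $\sqrt2$. Increasing diagonal entries of $T$
increases $GT^2G^T$, and so cannot decrease any singular value of $GT$.
We may therefore assume that
$$
 T=\diag(\sqrt2\,I_{m_1},T_2),\qquad T_2\text{ invertible}.
$$
Split $G=[G_1,G_2]$ accordingly, and condition on $G_2$. Almost surely
the orthogonal complement of its range has dimension $a=m_1+k\ge n/2$.
Let the columns of $Q$ be an orthonormal basis of this complement.
Then $Q^TG_1$ is an $a\times m_1$ standard Gaussian matrix.

Append $k$ independent Gaussian columns to $Q^TG_1$, and apply
\eqref{gauss:szarek} with $j=2d\le a/2$. Outside an event of probability
$Ce^{-cd^2}$, the square matrix has norm at most $Cd/\sqrt n$ on a
$2d$-dimensional subspace. The intersection $W$ of that subspace with
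the coordinate subspace $\R^{m_1}$ has dimension at least $2d-k\ge d$.

For $b\in W$, choose $b'$ linearly in $b$ so that $G_2T_2b'$ cancels the
component of $\sqrt2\,G_1b$ in the range of $G_2$. Then
$$
 |GT(b,b')|=\sqrt2\,|Q^TG_1b|\le\frac{C'd}{\sqrt n}\,|(b,b')|.
$$
The vectors $(b,b')$ form a subspace of dimension at least $d$, and the
min-max principle completes the proof.
\end{proof}

\subsection{Proof of the lower bound}

\begin{proof}[Proof of Theorem~\ref{gauss:main}]
Fix $k$, put $m=n-k$, and let $\Delta=\gamma\sqrt{n/d}$. The absolute
constant $0<\gamma\le1/3$ will be chosen below. If $\Delta\le1$, then
$\delta_k(X_\Gamma)\ge\Delta$ trivially. So assume $\Delta>1$; in
particular $d\le n/8$.

\emph{A sparse representation.}
Suppose that $\mathcal G$ holds and $\delta_k(X_\Gamma)<\Delta$. Choose a
factorization with $\|\alpha\|\le1$ and $\|\beta\|\le\Delta$. The $4n$
vectors $\pm\beta g_j$ have norm at most $\Delta$, and their convex hull
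contains each $e_i=\beta\alpha e_i$. Apply Theorem~\ref{sparse:main} to
them. Subtracting the coefficient of $-g_j$ from that of $g_j$ gives a
$2n\times m$ matrix $A$ with $Z=\beta\Gamma A$. Its columns have
$\ell_1$ norm at most one, and it has at most
$$
 s=\lfloor C_2\Delta^2n\log^2n\rfloor
$$
nonzero entries, with $C_2$ absolute. The map $\beta'=Z^{-1}\beta$
satisfies
$$
 \beta'\Gamma A=I_m,\qquad|\beta'g_j|\le e\Delta\quad(1\le j\le2n).
$$
By \eqref{gauss:event},
$$
 \|\beta'\|_\F^2\le\frac{16}n\|\beta'\Gamma\|_\F^2
 \le32e^2\Delta^2\le(16\Delta)^2.
$$
Any left inverse of $\Gamma A$ has squared Frobenius norm at least
$\sum_js_j^\uparrow(\Gamma A)^{-2}\ge d\,s_d^\uparrow(\Gamma A)^{-2}$.
It follows that
\begin{align}\label{gauss:large}
 s_d^\uparrow(\Gamma A)\ge\frac{\sqrt d}{16\Delta}
 =\frac1{16\gamma}\,\frac d{\sqrt n}.
\end{align}

\emph{Rounding.}
Round each entry of $A$ toward zero to a multiple of $n^{-2}$, and call
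the result $A'$. Then $\|A-A'\|_\F\le\sqrt2/n$, so on $\mathcal G$ we have
$\|\Gamma(A-A')\|_\op\le5/\sqrt n$. Require $1/(16\gamma)>C_1+5$.
Then \eqref{gauss:large} gives
\begin{align}\label{gauss:rounded}
 s_d^\uparrow(\Gamma A')>C_1d/\sqrt n.
\end{align}
The matrix $A'$ belongs to the deterministic family $\mathcal A$ of
$2n\times m$ matrices with entries in $n^{-2}\mathbb Z$, at most $s$
nonzero entries, and columns of $\ell_1$ norm at most one. Every member
of $\mathcal A$ has squared Frobenius norm at most $m$.

\emph{The union bound.}
There are at most $2n^2$ positions and $2n^2+1$ values for an entry.
Since $d^3\ge n^2\log^3n$,
$$
 \log|\mathcal A|\le Cs\log n
 \le C_3\gamma^2\,\frac{n^2\log^3n}d\le C_3\gamma^2d^2.
$$
Require also $C_3\gamma^2\le c_1/2$. By Lemma~\ref{gauss:fixed}, the
probability that some member of $\mathcal A$ satisfies
\eqref{gauss:rounded} is at most $C_1e^{-c_1d^2/2}$. Outside this event
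and on $\mathcal G$, we have $\delta_k(X_\Gamma)\ge\Delta$.

Finally, $d^2\ge n^{4/3}\log^2n$. Adding the probabilities for the $n$
values of $k$, and that of the complement of $\mathcal G$, gives a total
of at most $Ce^{-cn}$.
\end{proof}

For large $n$ the event in Theorem~\ref{gauss:main} is nonempty, which
proves the lower bound in \eqref{intro:main}. For the finitely many
other $n$, that bound follows from $D(n,k)\ge1$ after decreasing $c$.
Theorems~\ref{basis:main} and~\ref{full:main} give the upper bound.

\end{document}
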